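\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}
\usepackage{relsize}
\usepackage[bbgreekl]{mathbbol}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{situation}[subsection]{Situation}
\newtheorem{remark}[subsection]{Remark}

\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}
\newcommand{\prism}{{\mathlarger{\mathbbl{\Delta}}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sH}{\mathscr{H}}
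\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\xra}{\xrightarrow}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Jordan blocks of the Sen operator on de Rham cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p$, and $X$ be a smooth proper scheme over $W(k)$. We consider the Sen operator $\Theta$ of Drinfeld and Bhatt--Lurie on $H^n_{\dR}(X_k/k)$, which satisfies $\Theta(\Theta+1)\cdots(\Theta+n)=0$. We prove that, for all $p$ and $n$, this is the minimal equation of $\Theta$ for some smooth hypersurface over $\ZZ_p$. In particular, the Jordan blocks of $\Theta$ can be arbitrarily large, and we determine which blocks occur in each degree. The main step is a complete computation of $\Theta$ for hypersurfaces of degree prime to $p$: the operator $\Theta^p-\Theta$ is the multiplication, in the Jacobian ring, by the $p$-derivation of the defining equation.
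\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

In \cite{DI}, Deligne and Illusie showed that a lift modulo $p^2$ of a smooth variety in characteristic $p$ decomposes its de Rham complex in degrees less than $p$. Drinfeld \cite{Dr} and Bhatt--Lurie \cite{BL1,BL2} found a structure behind this theorem that exists in all degrees. A lift provides an action on the de Rham complex of the divided power hull $\GG_m^{\sharp}$ of the multiplicative group, or equivalently an endomorphism $\Theta$, called the Sen operator. This operator acts by $-i$ on the $i$-th cohomology sheaf, and its generalized eigenspaces separate the degrees that are distinct modulo $p$. See Li--Mondal \cite{LM} for the place of this action among all the endomorphisms of the de Rham functor.

The degrees that are congruent modulo $p$ are linked by the nilpotent operator $N=\Theta^p-\Theta$. Petrov \cite{Pe} described this operator in degrees $\leqslant p$, in terms of the obstruction to lifting Frobenius, and he gave the first smooth projective examples with $N\neq 0$. This leaves open how far from semisimple $\Theta$ can be, and in particular whether some power of $N$ vanishes on the cohomology of all smooth projective varieties. Products of the known examples cannot decide this, because the condition $N^{p^r}=0$ is stable under products. To our knowledge, no smooth projective example with $N^p\neq0$ was known. In this article, we answer the question in every degree and for every prime.

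Let us state the results more precisely. Let $k$ be a perfect field of characteristic $p$, and $X$ be a smooth proper scheme over $W=W(k)$ with special fibre $Y$. On $H^n_{\dR}(Y/k)$, the operator $\Theta$ is annihilated by
\[
P_n(T)=T(T+1)\cdots(T+n).
\]
Our first result (Theorem~\ref{T:minimal}) says that $P_n$ is the minimal polynomial of $\Theta$ for some smooth hypersurface of relative dimension $n$ over $\ZZ_p$. For instance, if $p\nmid n+2$, one can take
\[
x_0^{n+2}+\cdots+x_{n+1}^{n+2}+p\,x_0\cdots x_{n+1}=0.
\]
Thus the extreme behaviour occurs for varieties with torsion free cohomology and degenerate Hodge--de Rham spectral sequence. It follows that a Jordan block of size $s$ and eigenvalue $-a$, with $0\leqslant a<p$, occurs in degree $n$ if and only if $a+(s-1)p\leqslant n$ (Theorem~\ref{T:blocks}). There is also an integral statement: every finite $W$-module with an endomorphism annihilated by $P_n$ is a quotient of a sum of copies of the Hodge--Tate cohomology of a single hypersurface (Theorem~\ref{T:lattice}).

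These results come from a formula for $\Theta$ on any smooth hypersurface $X=\{f=0\}$ of degree $d\geqslant3$ prime to $p$ (Theorem~\ref{T:formula}). Over the complex numbers, Griffiths \cite{Gr} identified the primitive Hodge cohomology of a hypersurface with a sum of graded pieces of its Jacobian ring. We construct an analogous identification for $H^n_{\dR}(Y/k)$, under which $N$ becomes the multiplication by
\[
\delta(f)=\frac{f^{\sigma}(x_0^p,\dots,x_{n+1}^p)-f(x_0,\dots,x_{n+1})^p}{p}.
\]
To prove it, we compute the de Rham complex by prismatic envelopes of $X$ in the powers of the projective space. Differentiation in the normal direction gives a map $\partial$ from this complex to its twist by $\cO(-d)$, and one has $N=\delta(f)\partial^p$ on the nose (Proposition~\ref{P:partial}). We then show that the primitive cohomology is generated by a single twisted class under $\partial$ and the multiplication by polynomials.

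Several ingredients have predecessors. The formula for $N$ should be regarded as an explicit version, in all degrees, of Petrov's description. The torsor structure on prismatic envelopes that we use is due to Bhatt--Lurie \cite{BL2}; we derive the form that we need from a computation in \cite{Ti}. Finally, Ogus \cite{Og} used the $p$-th iterate of the Kodaira--Spencer map for hypersurfaces to show that Frobenius need not be divisible by $p^p$ on the $p$-th step of the Hodge filtration. Our examples are of the same kind as his.

We do not compute $\Theta$ for hypersurfaces of degree divisible by $p$, and we do not consider ramified base rings. In the integral case, we determine the modules that occur as quotients of cohomology groups, but not those that occur as cohomology groups themselves.

The article is arranged as follows. Section~\ref{S:envelopes} contains the preliminaries on prismatic envelopes. In Section~\ref{S:main}, we recall the Sen operator, state the formula for hypersurfaces, and deduce the theorem on the minimal polynomial. Section~\ref{S:local} gives the local description of $\Theta$ and the construction of $\partial$. In Section~\ref{S:jacobian}, we relate $\partial$ to the Jacobian ring and finish the proof of the formula. Section~\ref{S:realization} contains the realization theorems.

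\subsection{Notation}
We fix a perfect field $k$ of characteristic $p>0$, and we denote by $\sigma$ the Frobenius of $W=W(k)$. The Frobenius of a $\delta$-ring is denoted by $\phi$. We put $A=\ZZ_p[[u]]$ with $\delta(u)=0$, and $E=u-p$. Then $(A,(E))$ is a bounded prism with $A/E=\ZZ_p$, and
\[
\delta(E)\equiv-1 \mod (p,E).
\]
For a $p$-complete ring $R$, we write $R\{w_1,\dots,w_c\}^{\PD}$ for the $p$-completed divided power polynomial ring. A smooth $W$-scheme and its $p$-adic completion are denoted by the same letter.

\section{Preliminaries on prismatic envelopes}\label{S:envelopes}

\subsection{Regular pairs}\label{S:pairs}
By a \emph{regular pair} $(P,\fa)$, we mean a $p$-completely smooth $\delta$-$W$-algebra $P$ together with an ideal $\fa=(g_1,\dots,g_c)$, where $g_1,\dots,g_c$ is a regular sequence modulo $p$. We put $R=P/\fa$.

For a bounded prism $(B,J)$, let $\prism(P,\fa)_B$ be the prismatic envelope of $B\hot_{\ZZ_p}P$ along $(J,\fa)$. By \cite[Prop.~3.13]{BS}, it is $(p,J)$-completely flat over $B$, and its formation commutes with base change in $(B,J)$. For $B=A$, it is the $(p,E)$-completion of
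\[
P[[u]]\{Y_1,\dots,Y_c\}/(EY_j-g_j:1\leqslant j\leqslant c)_{\delta},
\]
the quotient of a free $\delta$-algebra by a $\delta$-ideal. We put
\[
D(P,\fa):=\prism(P,\fa)_A/E,
\]
and we write simply $D$ when the pair is understood. This is a $p$-complete and $p$-torsion free $R$-algebra. By the Hodge--Tate comparison for regular quotients \cite[Example~7.9]{BS}, $D/p$ is faithfully flat over $R/p$. For $g\in\fa$, we denote by $[g]\in D$ the class of $g/E$. Then $g\mapsto[g]$ is an $R$-linear map $\fa/\fa^2\to D$.

The presentation above gives isomorphisms
\begin{equation}\label{E:base-change}
D(P,\fa)\hot_PP'\cong D(P',\fa P'),\qquad D(P,\fa)\hot_PD(P,\fb)\cong D(P,\fa+\fb).
\end{equation}
In the first one, $P\to P'$ is a map of $p$-completely smooth $\delta$-$W$-algebras under which the $g_j$ remain regular modulo $p$. In the second one, the generators of $\fa$ and $\fb$ are assumed to form together a regular sequence modulo $p$.

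\begin{lemma}\label{L:generators}
Let $(P,\fa)$ be a regular pair.
\begin{enumerate}
\item For $g\in\fa$, we have $[g]^p=-\delta(g)$ in $D/p$.
\item Let $L$ be a $p$-torsion free and $p$-adically separated $D$-module. An $R$-linear derivation $D\to L$ that kills $[g_1],\dots,[g_c]$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $g=Ey$ in the envelope. Then $\delta(g)=\delta(E)\phi(y)+E^p\delta(y)$, and it suffices to reduce modulo $(p,E)$.

(2) For $r\geqslant1$, we have $\phi^r(E)\phi^r(Y_j)=\phi^r(g_j)$. Hence the class of $(p^{p^r}-p)\phi^r(Y_j)$ in $D$ lies in $R$. As $L$ is $p$-torsion free, the derivation kills the class of $\phi^r(Y_j)$ for $r\geqslant1$, and it does so for $r=0$ by assumption. A multiple of $\delta^r(Y_j)$ by a power of $p$ is a polynomial with integer coefficients in $Y_j,\dots,\phi^r(Y_j)$. So the derivation kills the classes of all the $\delta^r(Y_j)$, and these generate a dense $R$-subalgebra of $D$.
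\end{proof}

The following proposition says that $\Spf(D)$ is a torsor over $\Spf(R)$ under $(\GG_a^{\sharp})^c$ (cf.\ \cite[\S7]{BL2}).

\begin{proposition}\label{P:torsor}
There is an isomorphism
\[
D\hot_RD\xra{\sim}D\{w_1,\dots,w_c\}^{\PD}
\]
of algebras over the first copy of $D$, which sends $1\otimes[g_j]$ to $[g_j]+w_j$.
\end{proposition}

\begin{proof}
Let $T=(T_1,\dots,T_c)$ be variables with $\delta(T_j)=0$. By \cite[\S4]{Ti}, the prismatic envelope of the diagonal of $W[[u]]\langle T\rangle$ becomes, modulo $E$, the divided power polynomial ring over $W\langle T\rangle$ in the elements $(1\otimes T_j-T_j\otimes1)/E$. Setting $T_j\otimes1=0$ and using \eqref{E:base-change}, we obtain
\[
D(W\langle T\rangle,(T))=W\{w_1,\dots,w_c\}^{\PD},\qquad w_j=[T_j].
\]
Now put $P'=P\langle T\rangle$ and $\fa'=(g_j,T_j)_j=(g_j,g_j+T_j)_j$. Applying \eqref{E:base-change} to the two sets of generators, we get
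\[
D\{w_1,\dots,w_c\}^{\PD}\cong D(P',\fa')\cong D(P',(g_j)_j)\hot_{P'}D(P',(g_j+T_j)_j).
\]
Since the $T_j$ vanish in this ring, we may reduce both factors on the right modulo $(T)$. By base change along the $\delta$-map $P'\to P$ sending $T_j$ to $0$, each factor then becomes $D$. The element $[g_j]$ of the second factor corresponds to $[g_j+T_j]=[g_j]+w_j$.
\end{proof}

\begin{corollary}\label{C:derivations}
Let $(P,\fa)$ be a regular pair.
\begin{enumerate}
\item Let $L$ be a finite projective $R$-module, and $\lambda\colon\fa/\fa^2\to L$ be an $R$-linear map. There is a unique $R$-linear derivation
\[
\partial_\lambda\colon D\to D\otimes_RL
\]
such that $\partial_\lambda([g])=\lambda(g)$ for all $g\in\fa$. It is linear in $\lambda$ and functorial in $(P,\fa,L,\lambda)$.
\item Let $\partial_1,\dots,\partial_c$ be the derivations attached to the basis dual to $g_1,\dots,g_c$. They commute with each other. If $c=1$, the sequence
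\[
0\to R/p\to D/p\xra{\partial_1}D/p\to0
\]
is exact.
\end{enumerate}
\end{corollary}

\begin{proof}
For $b\in D$, let $\partial_j(b)$ be the coefficient of $w_j$ in the image of $1\otimes b$ under Proposition~\ref{P:torsor}. This is an $R$-linear derivation with $\partial_j([g_j])=1$ and $\partial_j([g_l])=0$ for $l\neq j$. We put $\partial_\lambda=\sum_j\partial_j\otimes\lambda(g_j)$. The uniqueness, the functoriality and the vanishing of the commutators follow from Lemma~\ref{L:generators}(2).

Assume that $c=1$. The derivations $1\otimes\partial_1$ and $\partial/\partial w_1$ of the $p$-torsion free ring $D\{w_1\}^{\PD}$ are $D$-linear and agree on $w_1$, so they are equal. After the faithfully flat base change $R/p\to D/p$, the exactness in (2) is therefore the divided power Poincar\'e lemma.
\end{proof}

\section{The Sen operator and the main theorems}\label{S:main}

\subsection{Hodge--Tate crystals}\label{S:crystals}
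A Hodge--Tate crystal attaches to each bounded prism $(B,J)$ a derived $p$-complete complex of $B/J$-modules, compatibly with completed base change. We denote by $\{i\}$ the twist by $(J/J^2)^{\otimes i}$. By \cite[\S3.5]{BL1}, every Hodge--Tate crystal carries an endomorphism $\Theta$, the Sen operator, with the following properties:
\begin{itemize}
\item it commutes with all morphisms of crystals;
\item it satisfies the Leibniz rule on tensor products;
\item it acts by $i$ on the crystal $(J/J^2)^{\otimes i}$, and by $0$ on constant crystals.
\end{itemize}

Let $X$ be a smooth $p$-adic formal scheme over $W$ with special fibre $Y$. Then
\[
(B,J)\mapsto\overline{\prism}_{(X\hot_{\ZZ_p}B/J)/(W\hot_{\ZZ_p}B)}
\]
is a Hodge--Tate crystal with values in complexes of $\cO_X$-modules. We denote by $\widetilde\cK_X$ its value at $(A,(E))$, and we put $\cK_X=\widetilde\cK_X\otimes^L_Wk$. By the Hodge--Tate comparison \cite[Theorem~4.11]{BS}, we have functorial isomorphisms
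\[
\sH^i(\widetilde\cK_X)\cong\Omega^i_{X/W},\qquad\sH^i(\cK_X)\cong\Omega^i_Y,
\]
and $\Theta$ acts on these sheaves by $-i$. Here we have used $E$ to trivialize the twist $\{-i\}$.

The base change $u\mapsto0$ and the crystalline comparison \cite[Theorem~5.2]{BS} give a functorial $\cO_Y$-linear isomorphism
\begin{equation}\label{E:de-Rham}
\cK_X\cong F_*\Omega^\bullet_Y,
\end{equation}
where $F$ is the absolute Frobenius of $Y$. The resulting endomorphism of the de Rham complex is the one of \cite[\S4.7]{BL1}. We identify $H^n_{\dR}(Y/k)$ with $H^n(Y,\cK_X)$. This twists the $k$-linear structure by Frobenius, which has no effect on the Jordan type of $\Theta$.

\begin{lemma}\label{L:upper}
We have $P_n(\Theta)=0$ on $H^n(X,\widetilde\cK_X)$ and on $H^n_{\dR}(Y/k)$.
\end{lemma}

\begin{proof}
The canonical truncations induce on each group an increasing filtration $\Fil_i$ with jumps in $[0,n]$, called the conjugate filtration. The operator $\Theta$ acts by $-i$ on its $i$-th graded piece.
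\end{proof}

\begin{situation}\label{A:hypersurface}
Let $n\geqslant1$, and let $d\geqslant3$ be prime to $p$. Let $f\in W[x_0,\dots,x_{n+1}]$ be a form of degree $d$ that defines a hypersurface $X\subset\PP=\PP^{n+1}_W$ smooth over $W$. We use the $\delta$-structure with $\delta(x_i)=0$, so that $\delta(f)$ is a form of degree $pd$. We put
\[
S=k[x_0,\dots,x_{n+1}],\qquad\fj=\Big(\frac{\partial f}{\partial x_0},\dots,\frac{\partial f}{\partial x_{n+1}}\Big)\subset S,\qquad M=S/\fj.
\]
By Euler's relation, $\fj$ contains the reduction of $f$. Hence the Jacobian ring $M$ is an Artinian graded complete intersection. Its socle lies in degree $\rho=(n+2)(d-2)$, and the pairings $M_e\times M_{\rho-e}\to M_\rho$ are perfect. For $j\geqslant0$, we put
\[
t_j=(j+1)d-n-2.
\]
Note that $M_{t_0}=S_{t_0}$, and that $M_{t_j}=0$ for $j>n$.
\end{situation}

We can now state the formula for the Sen operator of a hypersurface.

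\begin{theorem}\label{T:formula}
In Situation~\ref{A:hypersurface}, there is an isomorphism
\[
\Phi\colon H^n_{\dR}(\PP_k/k)\oplus\bigoplus_{j=0}^nM_{t_j}\xra{\sim}H^n_{\dR}(Y/k),
\]
given by restriction on the first summand, such that for all $h\in M_{t_j}$ one has
\[
(\Theta^p-\Theta)\Phi(h)=\Phi(\delta(f)h),\qquad\Theta\,\Phi(h)=\Phi\Big((j-n)h-\sum_{r\geqslant0}\delta(f)^{p^r}h\Big).
\]
\end{theorem}

The first summand is zero if $n$ is odd, and it is a line on which $\Theta$ acts by $-n/2$ if $n$ is even. We postpone the proof to \S\ref{S:end}, and we first draw the consequence for the minimal polynomial.

\begin{theorem}\label{T:minimal}
\begin{enumerate}
\item In Situation~\ref{A:hypersurface}, assume that $d\geqslant n+2$, and let $\nu\geqslant1$ be the least integer such that $\delta(f)^\nu=0$ in $M$. For $0\leqslant a\leqslant\min(n,p-1)$, the largest Jordan block of $\Theta$ on $H^n_{\dR}(Y/k)$ with eigenvalue $-a$ has size
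\[
\min\Big(\nu,\Big\lfloor\frac{n-a}{p}\Big\rfloor+1\Big).
\]
In particular, if $n\geqslant p$, then $\Theta$ is semisimple if and only if $\delta(f)=0$ in $M$.
\item For every prime $p$ and every $n\geqslant1$, there is a smooth hypersurface $X\subset\PP^{n+1}_{\ZZ_p}$ such that the minimal polynomial of $\Theta$ on $H^n_{\dR}(X_k/k)$ is $P_n$ for all $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Theorem~\ref{T:formula}, the generalized eigenspace of $-a$ is the sum of the $M_{t_j}$ with $n-j\equiv a\bmod p$, together with at most one further eigenline. On this sum, $\Theta+a$ is the multiplication by $\delta(f)$ composed with an automorphism that commutes with it. This gives the upper bound.

Conversely, let $m\geqslant0$ satisfy $m<\nu$ and $a+pm\leqslant n$, and put $j=n-a-pm$. Since $d\geqslant n+2$, we have
\[
0\leqslant t_j\quad\text{and}\quad t_j+pmd=t_{n-a}\leqslant\rho.
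\]
As $\delta(f)^m\neq0$ in $M$, there is a monomial $b$ of degree $\rho-pmd$ with $\delta(f)^mb\neq0$. If $h$ is a monomial of degree $t_j$ dividing $b$, then $\delta(f)^mh\neq0$. So there is a block of size at least $m+1$.

(2) Choose $d\geqslant n+2$ prime to $p$, and so large that $n\lceil d/(n+2)\rceil\leqslant d-2$. Let $v$ be a monomial of degree $d$ whose exponents are at most $\lceil d/(n+2)\rceil$, and put
\[
f_0=x_0^d+\cdots+x_{n+1}^d,\qquad f=f_0+pv.
\]
The special fibre is the Fermat hypersurface, so $X$ is smooth and $\fj=(x_0^{d-1},\dots,x_{n+1}^{d-1})$. Since $f^p\equiv f_0^p\bmod p^2$, we have $\delta(f)\equiv\delta(f_0)+v^p\bmod p$. Now $\delta(f_0)$ is a polynomial without constant term in the $x_i^d$. Hence $\delta(f)=v^p$ in $M$. The exponents of $v^n$ are at most $d-2$, so $v^n\neq0$ in $M$ and $\nu>\lfloor n/p\rfloor$. We conclude by (1), since $\lfloor(n-a)/p\rfloor+1$ is the multiplicity of $-a$ as a root of $P_n$ modulo $p$.
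\end{proof}

\begin{example}\label{Ex:Dwork}
Assume that $d=n+2$ is prime to $p$ and that $n\geqslant p$. Put $v=x_0\cdots x_{n+1}$, and consider a smooth member
\[
f=x_0^d+\cdots+x_{n+1}^d-d\,zv,\qquad z\in W,
\]
of the Dwork family. We have $x_i^d=zv$ in $M$ for all $i$, so the addition formula for $\delta$ gives
\[
\delta(f)=\Big(\delta(-dz)+\frac{d+(-d)^p}{p}z^p\Big)v^p=-d\,\delta(z)\,v^p\quad\text{in }M.
\]
Thus $\Theta$ is semisimple exactly when $z$ is congruent modulo $p^2$ to a Teichm\"uller representative. If $z$ has valuation $1$, then $v^n\neq0$ in $M$, and the minimal polynomial of $\Theta$ is $P_n$.
\end{example}

\section{Local description of the Sen operator}\label{S:local}

For a regular pair $(P,\fa)$, the rule $(B,J)\mapsto\prism(P,\fa)_B/J$ is a Hodge--Tate crystal of $R$-algebras. Its value at $(A,(E))$ is $D=D(P,\fa)$, which therefore carries a Sen operator.

\begin{proposition}\label{P:Euler}
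With the notation of Corollary~\ref{C:derivations}, we have
\[
\Theta=-\sum_{j=1}^c[g_j]\,\partial_j\quad\text{on }D,\qquad\Theta^p-\Theta=\sum_{j=1}^c\delta(g_j)\,\partial_j^p\quad\text{on }D/p.
\]
\end{proposition}

\begin{proof}
By the properties listed in \S\ref{S:crystals}, $\Theta$ is an $R$-linear derivation of $D$. An element $g\in\fa$ lies in $J\prism(P,\fa)_B$ for every $(B,J)$. It thus defines a morphism from the unit crystal to the twist by $\{1\}$ of our crystal, and the Leibniz rule gives $\Theta([g])=-[g]$. The first formula now follows from Lemma~\ref{L:generators}(2).

The operators $\theta_j=[g_j]\partial_j$ commute with each other, so $\Theta^p-\Theta=-\sum_j(\theta_j^p-\theta_j)$ on $D/p$. Since $\partial_j([g_j])=1$, we have on $D/p$
\[
[g_j]^p\,\partial_j^p=\theta_j(\theta_j-1)\cdots(\theta_j-p+1)=\theta_j^p-\theta_j.
\]
We conclude by Lemma~\ref{L:generators}(1).
\end{proof}

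\subsection{\v{C}ech--Alexander complexes}\label{S:CA}
For the rest of this section, we are in Situation~\ref{A:hypersurface}. The Frobenius lift $x_i\mapsto x_i^p$ makes $\cO_{\PP}$ a sheaf of $\delta$-rings. Let $U=\Spf(P)$ be an affine open subset of a standard chart $\{x_b\neq0\}$, with coordinates $T_i=x_i/x_b$ for $i\neq b$. Put $g=f/x_b^d$ and $R=P/(g)$. Then
\[
\delta(T_i)=0,\qquad\delta(g)=\delta(f)/x_b^{pd}.
\]
For $m\geqslant0$, let $P(m)$ be the completed tensor product over $W$ of $m+1$ copies of $P$, indexed by $[m]=\{0,\dots,m\}$. We write $h^{(l)}$ for an element $h\in P$ placed in the $l$-th copy. The kernels of $P(m)\to P$ and of $P(m)\to R$ are
\[
\fb_m=\big(T_i^{(l)}-T_i^{(0)}:i\neq b,\ 1\leqslant l\leqslant m\big),\qquad\fa_m=(g^{(0)})+\fb_m,
\]
and the displayed generators form a regular sequence modulo $p$. We put
\[
C^m=D(P(m),\fb_m),\qquad D^m=D(P(m),\fa_m).
\]
Then $C^\bullet$ is a cosimplicial $P$-algebra, $D^\bullet$ is a cosimplicial $R$-algebra, and there is a natural map $C^\bullet\to D^\bullet$. All of this is functorial in $U$ and independent of the chart.

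For a bounded prism $(B,J)$, the envelope $\prism(P,(g))_B$ covers the final object of the prismatic topos of $R\hot B/J$ relative to $W\hot B$. Indeed, its product with an object $B'$ of the site is the prismatic envelope of the surjection $B'\hot_WP\to B'/JB'$, which is a flat cover of $B'$ by \cite[Prop.~3.13]{BS}. Its \v{C}ech nerve is $\prism(P(\bullet),\fa_\bullet)_B$. Hence this cosimplicial ring, taken modulo $J$, computes the Hodge--Tate cohomology, functorially in $B$ and $U$ (cf.\ \cite[\S4.2]{BS}). The same holds for $\fb_\bullet$, with $P$ in place of $R$.

From now on, we represent $\cK:=\cK_X$ and $\cK_{\PP}$ by the complexes of sheaves associated to $U\mapsto D^\bullet/p$ and $U\mapsto C^\bullet/p$. By the functoriality in $B$, the Sen operator of $\cK$ is given termwise by Proposition~\ref{P:Euler}. The terms of $\cK_{\PP}$ are flat over $\cO_{\PP_k}$, so the complex
\[
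\cC:=\cK_{\PP}\otimes_{\cO_{\PP_k}}\cO_Y
\]
represents the derived restriction of $\cK_{\PP}$ to $Y$. We have $\sH^i(\cC)=\Omega^i_{\PP_k}|_Y$, and the natural map $\cC\to\cK$ induces the restriction of differential forms on the cohomology sheaves.

\subsection{The normal derivative}
The multiplication $P(m)\to P$ induces $R$-linear maps
\[
\lambda\colon\fa_m/\fa_m^2\to(g)/(g^2)=\Gamma(U,\cO_X(-d)),
\]
which are compatible with the cosimplicial structure and with the restrictions in $U$. By Corollary~\ref{C:derivations}(1), the derivations $\partial_\lambda$ define an $\cO_Y$-linear map of complexes
\[
\partial\colon\cK\to\cK(-d).
\]
We use the same letter for its twists, and we denote by $\partial^j\colon\cK\to\cK(-jd)$ its iterates. If we trivialize $\cO_X(-d)$ on $U$ by $g$, then $\partial$ is the derivation of $D^m$ that sends $[g^{(0)}]$ to $1$ and kills the elements $[T_i^{(l)}-T_i^{(0)}]$.

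\begin{proposition}\label{P:partial}
The map $\partial$ has the following properties.
\begin{enumerate}
\item The sequence of complexes $0\to\cC\to\cK\xra{\partial}\cK(-d)\to0$ is exact.
\item We have $\Theta\partial=\partial(\Theta+1)$ and $\Theta^p-\Theta=\delta(f)\,\partial^p$.
\item For each $i$, the map $\frac{\partial f}{\partial x_i}\cdot\partial\colon\cK\to\cK(-1)$ is $\cO_Y$-linearly homotopic to zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{E:base-change}, we have $D^m=C^m\hot_PD^0$, where $D^0$ is attached to the $0$-th copy of $P$. By Lemma~\ref{L:generators}(2), the derivation $\partial$ of $D^m$ is $1\otimes\partial$. So our sequence is obtained, in degree $m$, by tensoring the sequence of Corollary~\ref{C:derivations}(2) for $D^0$ with the flat $P/p$-module $C^m/p$.

(2) The first identity follows from the first formula of Proposition~\ref{P:Euler}. For the second one, note that
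\[
\delta\big(T_i^{(l)}-T_i^{(0)}\big)=\frac{(T_i^{(l)})^p-(T_i^{(0)})^p-(T_i^{(l)}-T_i^{(0)})^p}{p}
\]
maps to zero in $R$. Thus the second formula of Proposition~\ref{P:Euler} reads $\Theta^p-\Theta=\delta(g)\partial^p$ on $D^m/p$. This is the expression of $\delta(f)\partial^p$ in the chosen trivialization.

(3) Let $\xi=\partial/\partial x_i$, viewed as a global section of $T_{\PP}(-1)$. For $l\in[m]$, define
\[
\lambda_l\colon\fa_m/\fa_m^2\to\Gamma(U,\cO_X(-1))
\]
by applying $\xi$ in the $l$-th copy of $P$, and then mapping to $R$. For an order preserving map $\alpha\colon[m]\to[1]$, put
\[
h_\alpha=\sum_{\alpha(l)=1}\partial_{\lambda_l}\colon D^m\to D^m(-1).
\]
Let $\beta\colon[m']\to[m]$ be order preserving. By the chain rule, the pullback of $\lambda_l$ along $\beta_*\colon P(m')\to P(m)$ is $\sum_{\beta(l')=l}\lambda_{l'}$. Corollary~\ref{C:derivations}(1) then gives $h_\alpha\circ\beta_*=\beta_*\circ h_{\alpha\beta}$. Hence $(h_\alpha)_\alpha$ is a cosimplicial homotopy, and it is functorial in $U$. For the constant map $\alpha=0$, we have $h_\alpha=0$. For the constant map $\alpha=1$, we have $h_\alpha=\frac{\partial f}{\partial x_i}\cdot\partial$, because $\sum_l\lambda_l=\frac{\partial f}{\partial x_i}\cdot\lambda$.
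\end{proof}

\section{De Rham cohomology and the Jacobian ring}\label{S:jacobian}

We remain in Situation~\ref{A:hypersurface}, with the notation of Section~\ref{S:local}. We will use the following facts, which hold over any field \cite[\S\S1--2]{De}.
\begin{itemize}
\item (Bott's formula.) For $q\leqslant n$ and $i\geqslant1$, the group $H^q(\PP_k,\Omega^i_{\PP_k}(m))$ is zero, unless $q=0$ and $m>i$, or $q=i$ and $m=0$.
\item The groups $H^q(X,\Omega^i_{X/W})$ are free over $W$, and their formation commutes with base change. The Hodge--de Rham spectral sequence of $Y$ degenerates at $E_1$.
\end{itemize}
By counting dimensions, the conjugate spectral sequence of $Y$ degenerates as well. So the conjugate filtration of $H^n(Y,\cK)$ satisfies
\[
\Fil_i/\Fil_{i-1}=H^{n-i}(Y,\Omega^i_Y).
\]

\begin{lemma}\label{L:graded}
The map $\partial$ lifts to a map of filtered complexes $\tau_{\leqslant\bullet}\cK\to\tau_{\leqslant\bullet-1}\cK(-d)$ in the filtered derived category. For $1\leqslant i\leqslant n$, the induced map $\kappa_i$ on the graded pieces fits into a distinguished triangle
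\begin{equation}\label{E:triangle}
\Omega^i_{\PP_k}|_Y\to\Omega^i_Y\xra{\kappa_i}\Omega^{i-1}_Y(-d)[1]\to,
\end{equation}
whose first arrow is the restriction of forms.
\end{lemma}

\begin{proof}
The maps $\sH^i(\cC)\to\sH^i(\cK)$ are surjective. By Proposition~\ref{P:partial}(1), $\partial$ is therefore termwise surjective and zero on the cohomology sheaves. Let $Q_i\subset\cK(-d)$ be the image of $\tau_{\leqslant i}\cK$. It agrees with $\cK(-d)$ in degrees $<i$, it consists of the boundaries in degree $i$, and it is zero in degrees $>i$. Thus the inclusion $\tau_{\leqslant i-1}\cK(-d)\subset Q_i$ is a quasi-isomorphism. We get \eqref{E:triangle} by taking graded pieces in the exact sequences
\[
0\to\tau_{\leqslant i}\cC\to\tau_{\leqslant i}\cK\to Q_i\to0.\qedhere
\]
\end{proof}

Recall that $\Omega^n_Y\cong\cO_Y(t_0)$. We now lift a generator of this line bundle to $\cK$.

\begin{lemma}\label{L:section}
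There is a class $s\in H^n(Y,\cK(-t_0))$ that is killed by a power of $\Theta+n$, and whose image $e_0\in H^0(Y,\Omega^n_Y(-t_0))$ is nowhere zero.
\end{lemma}

\begin{proof}
On $(n+1)$-forms, the pullback by the Frobenius lift of $\PP$, divided by $p^{n+1}$, gives a linear section $\Omega^{n+1}_{\PP_k}\to F_*\Omega^{n+1}_{\PP_k}$ of the Cartier operator. We view it as a map of complexes
\[
\Omega^{n+1}_{\PP_k}[-n-1]\to F_*\Omega^\bullet_{\PP_k}.
\]
This map is an isomorphism on $\sH^{n+1}$. Its composite with the restriction to $F_*\Omega^\bullet_Y$ is zero, since $\Omega^{n+1}_Y=0$. By \eqref{E:de-Rham} and adjunction, we obtain in the derived category of $\cO_Y$-modules a map
\[
\cO_Y(-n-2)[-n-1]\to\cC,
\]
which is an isomorphism on $\sH^{n+1}$ and becomes zero in $\cK$. By Proposition~\ref{P:partial}(1), it factors through the boundary map $\cK(-d)[-1]\to\cC$. The latter is also an isomorphism on $\sH^{n+1}$, because $\sH^n(\cC)\to\sH^n(\cK)$ is surjective and $\sH^{n+1}(\cK)=0$. We thus get a class in $H^n(Y,\cK(-t_0))$ whose image $e_0$ generates $\Omega^n_Y(-t_0)$.

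The space $H^n(Y,\cK(-t_0))$ is finite dimensional, and $\Theta$ acts by $-n$ on $H^0(Y,\Omega_Y^n(-t_0))$. So we may replace the class by its component in the generalized eigenspace of $-n$, without changing $e_0$.
\end{proof}

For $1\leqslant j\leqslant n$, we define inductively
\[
e_j:=\kappa_{n-j+1}(e_{j-1})\in H^j(Y,\Omega^{n-j}_Y(-t_j)).
\]

\begin{lemma}\label{L:socle}
Let $h\in S$ be a homogeneous element that does not lie in $\fj$. Then $he_n\neq0$.
\end{lemma}

\begin{proof}
We show first that $e_n\neq0$. By \eqref{E:triangle}, it is enough to check that
\[
H^j\big(Y,\Omega^{n-j}_{\PP_k}(-t_j)|_Y\big)=0\qquad\text{for }0\leqslant j\leqslant n-1.
\]
This group sits in an exact sequence between
\[
H^j\big(\PP_k,\Omega^{n-j}_{\PP_k}(-t_j)\big)\quad\text{and}\quad H^{j+1}\big(\PP_k,\Omega^{n-j}_{\PP_k}(-t_{j+1})\big).
\]
By Bott's formula, the first group can be nonzero only in two cases: either $j=0$ and $n+2-d>n$, or $n=2j$ and $(j+1)d=2j+2$. The second group can be nonzero only if $n=2j+1$ and $(j+2)d=2j+3$. All three cases are excluded by $d\geqslant3$.

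Next, we show that $\fj e_n=0$. Under the isomorphism $\Omega^n_{\PP_k}\cong T_{\PP_k}(-n-2)$, the restriction $\Omega^n_{\PP_k}|_Y\to\Omega^n_Y$ is, up to a nonzero scalar, a twist of $df\colon T_{\PP_k}|_Y\to\cO_Y(d)$. Hence $\frac{\partial f}{\partial x_i}e_0$ lifts to a global section of a twist of $\Omega^n_{\PP_k}|_Y$. By \eqref{E:triangle}, we get $\frac{\partial f}{\partial x_i}e_1=0$, and so $\frac{\partial f}{\partial x_i}e_n=0$.

Since $t_0+t_n=\rho$, Serre duality identifies $e_n$ with a nonzero linear form on $H^0(Y,\cO_Y(\rho))$, which is a quotient of $S_\rho$. This form kills $\fj_\rho$, so it induces an isomorphism $M_\rho\cong k$. If $h\notin\fj$, there is a form $b$ such that $bh$ generates $M_\rho$. Then $bhe_n\neq0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:formula}}\label{S:end}
For $j\geqslant0$ and $h\in S_{t_j}$, we put
\[
\Phi(h):=h\,\partial^j(s)\in H^n(Y,\cK).
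\]
This depends only on the class of $h$ in $M_{t_j}$. For $j\geqslant1$, this follows from Proposition~\ref{P:partial}(3), and for $j=0$ we have $\fj_{t_0}=0$.

By Proposition~\ref{P:partial}(2) and Lemma~\ref{L:section}, the class $\Phi(h)$ lies in the generalized eigenspace of $\Theta$ for the eigenvalue $j-n$, and $N=\Theta^p-\Theta$ satisfies
\[
N\Phi(h)=\delta(f)h\,\partial^{j+p}(s)=\Phi(\delta(f)h).
\]
On this generalized eigenspace, $\Theta'=\Theta-(j-n)$ is nilpotent and $N=\Theta'^p-\Theta'$. Therefore $\Theta'=-\sum_{r\geqslant0}N^{p^r}$. This proves both formulas of the theorem, and it remains to see that $\Phi$ is bijective.

By Lemma~\ref{L:graded}, for $h\in M_{t_j}$ the class $\Phi(h)$ lies in $\Fil_{n-j}$, and its image in $H^j(Y,\Omega^{n-j}_Y)$ is $\pm he_j$. The composite $\kappa_1\cdots\kappa_{n-j}$ sends $he_j$ to $he_n$, which is nonzero for $h\neq0$ by Lemma~\ref{L:socle}. If $n$ is odd, this shows that $\Phi$ is injective.

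Assume that $n=2j$. The line $H^n_{\dR}(\PP_k/k)$ maps into $\Fil_j$. Its image in $H^j(Y,\Omega^j_Y)$ is spanned by $c_1(\cO_Y(1))^j$, which is nonzero because its square has degree $d\neq0$ in $k$. This class comes from $\Omega^j_{\PP_k}|_Y$, so it is killed by $\kappa_j$. Hence it is not of the form $he_j$, and $\Phi$ is again injective.

Finally, the source and the target of $\Phi$ have the same dimension. Indeed, by the facts recalled above, $\dim H^n_{\dR}(Y/k)$ is the $n$-th Betti number of a smooth complex hypersurface of degree $d$ and dimension $n$. The Hilbert series of $M$ is $(1+T+\cdots+T^{d-2})^{n+2}$ over any field. So the equality follows from Griffiths' theorem \cite{Gr} over the complex numbers. \qed

\section{Realization of Sen modules}\label{S:realization}

We now show that the relation of Lemma~\ref{L:upper} is the only restriction on the Jordan blocks, and on the integral Sen modules that are quotients of cohomology groups.

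\begin{theorem}\label{T:blocks}
Let $n\geqslant0$, $s\geqslant1$ and $0\leqslant a<p$ be integers. The following conditions are equivalent:
\begin{enumerate}
\item there is a smooth proper $W$-scheme $X$ such that $\Theta$ has a Jordan block of size $s$ and eigenvalue $-a$ on $H^n_{\dR}(X_k/k)$;
\item there is such an $X$ that is a product of smooth hypersurfaces defined over $\ZZ_p$;
\item $a+(s-1)p\leqslant n$.
\end{enumerate}
\end{theorem}

\begin{proof}
It is clear that (2) implies (1), and (1) implies (3) by Lemma~\ref{L:upper}. Assume (3), and put $n'=a+(s-1)p$. The multiplicity of $-a$ as a root of $P_{n'}$ modulo $p$ is $s$. By Theorem~\ref{T:minimal}(2), there is a hypersurface $X'$ with the required block in degree $n'$; if $n'=0$, we take for $X'$ a point.

Let $Z$ be a smooth plane curve of positive genus over $\ZZ_p$. On $H^1_{\dR}(Z_k/k)$, the operator $\Theta$ is semisimple because $P_1$ has simple roots, and it vanishes on the nonzero subspace $H^1(Z_k,\cO)$. As $\Theta$ is functorial and satisfies the Leibniz rule, it is compatible with the K\"unneth decomposition. Hence $H^{n'}_{\dR}(X'_k/k)$ is a direct summand of the $k[\Theta]$-module $H^n_{\dR}(X_k/k)$, where $X=X'\times Z^{n-n'}$.
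\end{proof}

We put $\Lambda_n=W[T]/(P_n(T))$, and we let $T$ act on cohomology by $\Theta$.

\begin{theorem}\label{T:lattice}
Let $X$ be the base change to $W$ of the hypersurface constructed in Theorem~\ref{T:minimal}(2), and put $H=H^n(X,\widetilde\cK_X)$.
\begin{enumerate}
\item The $\Lambda_n$-module $H$ has a direct summand isomorphic to $\Lambda_n$. Consequently, every finite $\Lambda_n$-module is a quotient of a finite direct sum of copies of $H$.
\item For $0\leqslant i\leqslant n$, let $\pi_i$ be the projector of $H[1/p]$ onto the eigenspace of $-i$. Then $p^r\pi_i$ preserves $H$ if and only if $r\geqslant v_p(i!\,(n-i)!)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The terms $H^q(X,\Omega^i_{X/W})$ of the spectral sequence for $H^*(X,\widetilde\cK_X)$ are free over $W$. Its differentials vanish, since they commute with $\Theta$ and connect terms on which $\Theta$ acts by distinct integers. So all the groups $H^m(X,\widetilde\cK_X)$ are free, and $H/p=H^n(Y,\cK_X)$.

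(1) Since the minimal polynomial of $\Theta$ on $H/p$ is $P_n$, some element of $H/p$ has annihilator $(P_n)$ in $k[T]$. A lift of it defines a $\Lambda_n$-linear map $\Lambda_n\to H$ that is injective modulo $p$. The dual map
\[
\Hom_W(H,W)\to\Hom_W(\Lambda_n,W)
\]
is then surjective. Its target is free of rank one over $\Lambda_n$, because $P_n$ is monic. Hence it splits as a map of $\Lambda_n$-modules, and we get (1) by dualizing again.

(2) We have
\[
\pi_i=\frac{(-1)^i}{i!\,(n-i)!}\prod_{0\leqslant l\leqslant n,\ l\neq i}(\Theta+l).
\]
The product is a monic polynomial of degree $n$ in $\Theta$, so it is nonzero on $H/p$.
\end{proof}

\begin{remark}
For any smooth $X$ over $W$, the formula for $\pi_i$ splits the conjugate filtration of $H^n(X,\widetilde\cK_X)$ up to multiplication by $n!$, compatibly with $\Theta$. By Theorem~\ref{T:lattice}(2), the power of $p$ dividing $n!$ cannot be lowered for any $p$ and $n$, even for hypersurfaces.
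\end{remark}

\end{document}
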